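\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[The insulated conductivity problem]
{The insulated conductivity problem \\
with arbitrary convex insulators \\
and degenerate contact}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
The insulated conductivity problem asks how fast the electric field can grow between two insulators in $\R^n$, $n\ge3$, as their distance $\ve$ tends to zero. We determine the blow-up exponent for every pair of smooth convex insulators, with no assumption on their curvatures, vanishing orders or set of contact. The same formula holds for non-convex insulators of any topology which enclose no cavity, provided their boundaries never agree to second order at a contact point. For real-analytic insulators in these classes the upper and lower bounds match up to a constant.

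We also decide, for smooth insulators of any shape which enclose no cavity, when the Bao-Li-Yin bound $\ve^{-1/2}$ is attained. This happens exactly when the relative curvature has rank one at some contact point.
\end{abstract}

\maketitle

\section{Introduction}

Consider a bounded domain $\Omega\subset\R^n$, $n\ge 3$, and two subdomains $D_1,D_2$ which stay away from $\partial\Omega$ and are separated by a small distance of order $\ve$. All boundaries are smooth, and $\tilde\Omega=\Omega\setminus(\overline D_1\cup\overline D_2)$. Given $\varphi\in C^\infty(\partial\Omega)$, the \emph{insulated conductivity problem} is
\begin{equation}\label{pde}
\begin{aligned}
&\Delta u=0 &&\text{in }\tilde\Omega,\\
&\frac{\partial u}{\partial\nu}=0 &&\text{on }\partial D_1\cup\partial D_2,\\
&u=\varphi &&\text{on }\partial\Omega .
\end{aligned}
\end{equation}
Here $u$ is the electric potential in a conducting body with two insulating inclusions. The problem is to find the size of the field $\sup|\nabla u|$ as $\ve\to0$, in terms of the shapes of $D_1$ and $D_2$.

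For perfect conductors in place of insulators, the optimal rates were found by Bao-Li-Yin \cite{BLY1}. Sherman-Weinkove \cite{SW} extended them to narrow regions of non-trivial topology whose width is locally comparable to
\begin{equation}\label{SWgap}
\ve+\sum_{j=1}^{n-1}|x_j|^{2\alpha_j},\qquad 1\le\alpha_j\le\infty .
\end{equation}
Their rate is a function of $\sum_j 1/(2\alpha_j)$.

The insulated problem has proved harder. For disks in the plane the rate is $\ve^{-1/2}$ \cite{AKL,AKLLL}, and Bao-Li-Yin \cite{BLY2} obtained the upper bound $C\ve^{-1/2}$ in all dimensions. For $n\ge3$ and positively curved insulators this was improved by Li-Yang \cite{LY1}; see also Yun \cite{Yun} and Weinkove \cite{W} for balls. Finding the optimal rate was one of the open problems in Kang's survey \cite{K}. Dong-Li-Yang solved it for balls \cite{DLY1}. In \cite{DLY2} they showed that when the gap has positive definite Hessian, the exponent is given by an eigenvalue problem on $S^{n-2}$. Li-Zhao \cite{LZ} proved the endpoint estimate in that case, and a matching lower bound under symmetry assumptions. Gaps comparable to $\ve+|x'|^m$ were studied by Li-Yang \cite{LY2} and Zhao \cite{Z1,Z2}, and Dong-Yang-Zhu \cite{DYZ} showed that the field is bounded for a class of partially flat insulators. See \cite{DY} for a recent survey.

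Apart from the last one, these results concern a gap which closes at one point, to the same order in every direction. As far as we know, the rate has not been determined even for the gap $\ve+x_1^2+x_2^4$ in $\R^3$.

In this paper we find the exponent for all smooth convex insulators, for the geometries \eqref{SWgap}, and for non-convex insulators whose boundaries do not osculate. The answer is quite different from that of \cite{SW}. Only the directions of \emph{lowest} vanishing order matter. Also, flattening the insulators in some directions can make the field stronger: the gap $\ve+x_1^2+x_2^4$ gives the full rate $\ve^{-1/2}$, whereas two balls in $\R^3$ give $\ve^{-1+1/\sqrt2}$.

\bigskip
{\bf Statement of the main results.} \ As in \cite{SW}, we let $D_i=D_i^\ve$, $0\le\ve\le\ve_0$, be smooth families of domains in a fixed compact subset of $\Omega$. Their boundaries are parametrized by diffeomorphisms $F_i(\cdot,\ve):\partial D_i^0\to\partial D_i^\ve$, with $F_i$ smooth and $F_i(\cdot,0)$ the identity. We assume that
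\[
\dist(D_1^\ve,D_2^\ve)\ge c\,\ve
\]
for some $c>0$, and that the \emph{contact set} $Z=\partial D_1^0\cap\partial D_2^0$ is not empty. Throughout, $\ve$ is small and constants do not depend on it.

For $x\in\partial D_1^0$ near $Z$, let $\delta(x)=\delta_\ve(x)$ be the distance from $F_1(x,\ve)$ to $\partial D_2^\ve$ along the outer normal of $D_1^\ve$. This is smooth in $(x,\ve)$. We call $h=\delta_\ve|_{\ve=0}$ the \emph{gap function}. It is nonnegative and its zero set is $Z$. Since $\delta\ge c\ve$ and $\delta=h+O(\ve)$,
\begin{equation}\label{gap}
C^{-1}(\ve+h)\le\delta\le C(\ve+h).
\end{equation}
At $p\in Z$ the Hessian $D^2h(p)$ is the relative curvature, that is, the difference of the two second fundamental forms taken with respect to a common normal.

We call $p\in Z$ \emph{admissible} if at least one of the following holds.
\begin{enumerate}
\item[(I)] $D^2h(p)\neq0$.
\item[(II)] In some smooth coordinates on $\partial D_1^0$ near $p$ there is a convex function $H$ with $C^{-1}H\le h\le CH$.
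\end{enumerate}
If the two boundaries are written near $p$ as graphs $f\le g$, then $h$ is comparable to $g-f$. Hence (II) holds at every contact point when $D_1^0$ and $D_2^0$ are convex, and also under \eqref{SWgap}. In case (I) the set $Z$ can be very irregular, for instance a Cantor set.

Let $p$ be admissible, and let $m=m_p\in\{2,4,\dots,\infty\}$ be the order of vanishing of $h$ at $p$. If $m<\infty$, let $P=P_p$ be the term of degree $m$ in the Taylor series of $h$. It is a polynomial on the Euclidean space $T_p\partial D_1^0$. We will see that its zero set is a subspace $L$, and that $P$ is invariant under translation along $L$. Let $k=\dim L^\perp\ge1$. If $k=1$, put $a_p=0$. If $k\ge2$, let $\lambda$ be the first nonzero eigenvalue of
\[
-\dv_{S^{k-1}}(P\,\nabla_{S^{k-1}}f)=\lambda Pf\qquad\text{on the unit sphere }S^{k-1}\subset L^\perp,
\]
and let $a_p$ be the positive root of $a(a+m+k-2)=\lambda$. We always have $a_p<1$. Define
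\begin{equation}\label{beta}
\beta_p=\frac{1-a_p}{m_p}\quad(\beta_p=0\text{ if }m_p=\infty),\qquad \beta=\sup_{p\in Z}\beta_p .
\end{equation}
For $m=2$ and $k=n-1$ this is the exponent of \cite{DLY2}.

\begin{theorem}\label{main}
Suppose that every contact point is admissible, and let $u$ solve \eqref{pde}. Then for every $\tau>0$,
\[
\sup_{\tilde\Omega}|\nabla u|\le \frac{C_\tau}{\ve^{\beta+\tau}}\,\|\varphi\|_{C^2(\partial\Omega)} .
\]
This holds with $\tau=0$ if, for some constants $c>0$ and $N$,
\begin{equation}\label{loj}
h\ge c\,\dist(\cdot,Z)^N\quad\text{near }Z.
\end{equation}
\end{theorem}

Condition \eqref{loj} is satisfied under \eqref{SWgap}. By the \L ojasiewicz inequality it is also satisfied when $\partial D_1^0$ and $\partial D_2^0$ are real-analytic.

For the lower bound we need the touching insulators to enclose no cavity:

\medskip
$(*)$ \ The set $\Omega_0=\Omega\setminus\overline{D_1^0\cup D_2^0}$ is connected.
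\medskip

\noindent This is automatic for convex insulators, since $\overline{D_1^0\cup D_2^0}$ is then star-shaped. No symmetry is required.

\begin{theorem}\label{optimal}
Suppose that every contact point is admissible and that $(*)$ holds. Then the supremum in \eqref{beta} is attained. There is a proper linear subspace $\mathcal N\subset C^\infty(\partial\Omega)$, closed in the uniform norm, such that for each $\varphi\notin\mathcal N$ and all small $\ve>0$,
\[
\sup_{\tilde\Omega}|\nabla u|\ge\frac1{C\ve^{\beta}},
\]
with $C$ depending on $\varphi$.
\end{theorem}

We say that a statement holds for \emph{generic} $\varphi$ if it holds outside such a subspace. Thus for every pair of smooth convex insulators and generic $\varphi$,
\[
\lim_{\ve\to0}\frac{\log\sup_{\tilde\Omega}|\nabla u|}{\log(1/\ve)}=\max_{p\in Z}\beta_p ,
\]
and if they are also real-analytic then $\sup|\nabla u|$ is comparable to $\ve^{-\beta}$. Our last result does not assume admissibility.

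\begin{theorem}\label{rankone}
For arbitrary smooth insulators, $\sup_{\tilde\Omega}|\nabla u|=O(\ve^{-1/2})$. Moreover:
\begin{enumerate}
\item[(i)] If there is no $p\in Z$ at which $D^2h(p)$ has rank one, then $\sup_{\tilde\Omega}|\nabla u|=o(\ve^{-1/2})$ for every $\varphi$.
\item[(ii)] If there is such a point and $(*)$ holds, then $\sup_{\tilde\Omega}|\nabla u|\ge C^{-1}\ve^{-1/2}$ for generic $\varphi$.
\end{enumerate}
\end{theorem}

We point out two limitations. When \eqref{loj} fails we determine the exponent, but in general not the factor $\ve^{o(1)}$; in particular we do not recover the boundedness result of \cite{DYZ}. We also give no formula at points which are not admissible. Section \ref{secinad} shows that there the Taylor series of $h$ need not determine the rate.

As in \cite{DLY1,DLY2}, we average $u$ across the gap and compare it with solutions of $\dv(P\nabla v)=0$. In those papers $P$ is positive away from the origin, so the rescaled equation is uniformly elliptic on annuli. Here $P$ vanishes on $L$, and near $L$ the gap is not comparable to $\ve+P$. When $L$ is a hyperplane, the Poincar\'e and Harnack inequalities fail for the weight $P$. We use instead a Hardy inequality along lines, which holds uniformly for the true gap. It shows that almost no energy lies near $L$. Estimates of this kind play a similar role in Simon's work on cylindrical tangent cones \cite{S}. For the lower bound we follow the leading homogeneous term of $u$ through all scales down to $\ve^{1/m}$. We show that this term can be excited from $\partial\Omega$ by the duality argument used for Runge approximation \cite{L}. Unique continuation from $\partial\Omega$ is also what drives the optimality proof in \cite{SW}.

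Section \ref{secprelim} collects estimates for the gap and for the model equation. Theorem \ref{main} is proved in Section \ref{secproof}, and Theorems \ref{optimal} and \ref{rankone} in Section \ref{secopt}. Section \ref{secex} contains examples.

\section{Preliminaries}\label{secprelim}

Put $d=n-1$. Balls $B_r$ lie in $\R^d$. By the maximum principle $|u|\le\sup|\varphi|$. Outside any fixed neighborhood of $Z$, standard estimates give $|\nabla u|\le C\|\varphi\|_{C^2}$.

Fix $p\in Z$ and a chart $x$ on $\partial D_1^0$, defined on a small ball, with $p=0$. In case (II) we use the chart given there. After a linear change the induced metric is the identity at $0$. Let $s$ be the distance from $F_1(x,\ve)$ along the outer normal. The narrow region is then $\{0<s<\delta(x)\}$, and we write
\[
G(x_0,r)=\{(x,s)\mid |x-x_0|<r,\ 0<s<\delta(x)\}.
\]
The Euclidean metric has the form $ds^2+g_{ij}(x,s,\ve)dx_idx_j$. Hence
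\[
\int_{G(x_0,r)}A\nabla u\cdot\nabla\psi\,dx\,ds=0,\qquad A=\sqrt{\det (g_{ij})}\begin{pmatrix}(g^{ij})&0\\0&1\end{pmatrix},
\]
for all $\psi\in H^1$ which vanish near $|x-x_0|=r$. In the narrow region,
\begin{equation}\label{Aclose}
|A-I|\le C(|x|+\ve).
\end{equation}
For $q\in Z$ near $p$, the \emph{chart centered at $q$} is obtained by the substitution $x\mapsto q+(g_{ij}(q,0,0))^{-1/2}x$. It has the same properties, uniformly in $q$.

The first lemma bounds the gradient by the oscillation on any scale where $\delta$ is roughly constant. The reflection in its proof is due to Bao-Li-Yin \cite{BLY2}.

\begin{lemma}\label{lemgrad}
Let $\ve>0$, $\Lambda\ge1$ and $\delta_0=\delta(x_0)$. Suppose that $B_\rho(x_0)$ lies in the chart, that $\delta_0\le\Lambda\rho$, and that $|\nabla\delta|\le\Lambda\delta_0/\rho$ on $B_\rho(x_0)$. Then for $0<s<\delta_0$ and $c\in\R$,
\[
|\nabla u(x_0,s)|^2\le\frac{C_\Lambda}{\delta_0\rho^{d+2}}\int_{G(x_0,\rho)}(u-c)^2 .
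\]
In particular $|\nabla u(x_0,s)|\le C_\Lambda\rho^{-1}\sup|\varphi|$.
\end{lemma}

\begin{proof}
Dividing $\rho$ by $2\Lambda$, we may assume $\delta_0/2\le\delta\le2\delta_0$ on $B_\rho(x_0)$. If $\rho\le10\delta_0$, the lemma is the usual estimate for the Neumann problem at scale $\delta_0$. Otherwise the same estimate bounds $|\nabla u(x_0,s)|^2$ by a multiple of the mean of $|\nabla u|^2$ on $G(x_0,\delta_0)$.

Flatten the region by $t=s\delta_0/\delta(x)$ and reflect $u$ evenly across the planes $t\in\delta_0\mathbb Z$. We get a solution $\tilde u$ of a uniformly elliptic equation $\dv(\tilde A\nabla\tilde u)=0$ on $B_\rho(x_0)\times\R$. The matrix $A_0=A(x_0,0,\ve)$ is block diagonal, so reflection does not change it. Therefore $|\tilde A-A_0|\le Cr/\rho$ on the $n$-dimensional ball of radius $r$ about $(x_0,0)$, for $\delta_0\le r\le\rho$.

Let $M_i$ and $\Phi_i$ be the mean and the $L^2$ mean oscillation of $\nabla\tilde u$ on the ball of radius $b^i\rho/2$. Compare $\tilde u$ with the solution for $A_0$ having the same boundary values. For a small fixed $b$, as long as the radius is at least $\delta_0$, this gives
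\[
\Phi_{i+1}\le\tfrac12\Phi_i+Cb^i(\Phi_i+|M_i|),\qquad |M_{i+1}|\le|M_i|+C_1\Phi_i .
\]
So $|M_i|+2C_1\Phi_i$ grows by a factor of at most $1+Cb^i$ at step $i$. It follows that the mean of $|\nabla u|^2$ on $G(x_0,\delta_0)$ is at most $C$ times its mean on $G(x_0,\rho/2)$. Caccioppoli's inequality finishes the proof.
\end{proof}

Next we show that $\rho$ can be taken close to $\delta_0^{1/m}$. We read $1/m$ as $0$ if $m=\infty$.

\begin{lemma}\label{lemder}
Let $p$ be admissible and $m=m_p$. There is a neighborhood of $p$ on which, for all $\tau\in(0,\frac12)$, $j\ge0$ and $\ve>0$,
\begin{equation}\label{der}
|D^j\delta|\le C_{j,\tau}\,\delta^{1-j(1/m+\tau)} .
\end{equation}
We have $m_q=m$ for all $q\in Z$ near $p$. If $m=2$ or if \eqref{loj} holds, then \eqref{der} holds near $p$ with $\tau=0$.
\end{lemma}

\begin{proof}
All derivatives of $\delta-h$ are $O(\ve)$. By \eqref{gap} it is enough to show, for small $t>0$, that
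\begin{equation}\label{der2}
h(x)\le t\quad\Longrightarrow\quad|D^jh(x)|\le Ct^{1-j(1/m+\tau)} .
\end{equation}
For $m=2$ and $\tau=0$ this is the inequality $|\nabla h|^2\le Ch$, which holds for every nonnegative $C^2$ function. So assume (II).

We use Markov's inequality in the following form. If a convex body $\Gamma$ contains a ball of radius $r$ and $T$ is a polynomial of degree less than $N$, then $\sup_\Gamma|D^jT|\le C_{N,d}\,r^{-j}\sup_\Gamma|T|$. Indeed, by John's theorem an affine map puts $\Gamma$ between $B_1$ and $B_d$. Its linear part has norm at most $d/r$, and all norms on the polynomials of degree less than $N$ are equivalent.

On the ball of radius $t^{1/m+\tau/2}$ about $p$ we have $h\le Ct$. By (II), $h\le Ct$ on the convex hull of this ball and $x$. Take an integer $N>2/\tau$ and shrink the hull towards $x$ by the factor $t^{1/N}$. The resulting body $\Gamma$ has diameter at most $Ct^{1/N}$, and it contains $x$ and a ball of radius $t^{1/m+\tau}$. The Taylor polynomial $T$ of $h$ at $x$ of degree $N-1$ therefore satisfies $|T|\le Ct$ on $\Gamma$. Markov's inequality gives \eqref{der2} for $j<N$, and for $j\ge N$ it is trivial.

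Letting $t\to0$ in \eqref{der2} shows that $m_q\ge m$ for $q\in Z$ near $p$. The reverse inequality holds by continuity.

Now assume \eqref{loj}. If $m=\infty$ then $h\le C\dist(\cdot,Z)^{N+1}$ near $p$, so $h$ vanishes near $p$ and \eqref{der2} is trivial. If $m<\infty$, we may take $N$ in \eqref{loj} to be an integer with $N\ge m$. A point $q\in Z$ nearest to $x$ has $|x-q|\le Ct^{1/N}$. The argument above, with $\Gamma$ the convex hull of $x$ and $B_{t^{1/m}}(q)$, gives \eqref{der2} with $\tau=0$.
\end{proof}

By \eqref{der} and Taylor's theorem, Lemma \ref{lemgrad} applies with $\rho=\delta_0^{1/m+\tau}$ whenever this number is small.

For $m$ even and $K\ge1$, let $\cP(m,K)$ be the set of nonnegative homogeneous polynomials $P$ of degree $m$ on $\R^d$ with
\begin{equation}\label{classP}
P(\xi)\le K|\xi|^m,\qquad P(e_1)\ge1/K,\qquad P(\xi+\xi')\le K\bigl(P(\xi)+P(\xi')\bigr).
\end{equation}
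We call a function $w\ge0$ \emph{$K$-convex along $e_1$} if $w(\xi)\le K\max\{w(\xi'),w(\xi'')\}$ whenever $\xi$ lies on a segment $[\xi',\xi'']$ parallel to $e_1$. Each $P\in\cP(m,K)$ has this property.

Let $p$ be admissible with $m<\infty$, and rotate the chart so that $P_p(e_1)>0$. There is a $K$ such that for all $q\in Z$ near $p$, on a ball of fixed size in the chart centered at $q$,
\begin{equation}\label{uniform}
P_q\in\cP(m,K)\quad\text{and}\quad\delta\text{ is $K$-convex along $e_1$ for all small }\ve\ge0 .
\end{equation}
In case (I) this holds because $P_q$ is a nonnegative quadratic form and $\partial_1^2h>0$. In case (II), the values of $h$ on any segment are at most $C$ times the larger end value, and this passes to $P_q(\xi)=\lim_{r\to0} r^{-m}h(r\xi)$. In both cases \eqref{gap} transfers the property from $h$ to $\delta$.

For $P\in\cP(m,K)$ we write
\[
\ell=P^{1/m},\qquad L=\{P=0\}.
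\]
By \eqref{classP}, $L$ is a subspace. For $e\in L$ the polynomial $t\mapsto P(\xi+te)$ is bounded, hence constant. Also $P\le C\ell(\xi)^m$ on the ball of radius $\ell(\xi)$ about $\xi$. Hence $|\nabla P|\le C\ell^{m-1}$, so $\ell$ is Lipschitz, with constant depending only on $d,m,K$. This uniformity matters, because $\dim L$ may jump as $q$ moves in $Z$.

\begin{lemma}\label{lemhardy}
Let $P\in\cP(m,K)$ and $\sigma\ge0$, and let $I$ be a closed segment parallel to $e_1$. Let $w\ge0$ be continuous and $K$-convex on $I$, with $|w-P|\le\sigma^m$. If $\psi$ is locally absolutely continuous on $\{w>0\}$ and vanishes near the ends of $I$, then
\[
\int_{I\cap\{w>0\}}\frac{w\,\psi^2}{(\sigma+\ell)^2}\le C\int_{I\cap\{w>0\}} w\,(\partial_1\psi)^2,\qquad C=C(d,m,K).
\]
\end{lemma}

\begin{proof}
Cut $I$ at a minimum point of $w$. Parametrize either half by the distance $t\in[0,T]$ from that point. Then $w(t)\le Kw(t')$ for $t\le t'$, so $\{w>0\}$ is empty or an interval ending at $T$.

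Put $b=\sigma+\ell(0)$. We have $P(0)\le P(t)+2\sigma^m$, and $t^mP(e_1)\le K(P(t)+P(0))$ by \eqref{classP}. Since $\ell$ is Lipschitz, $\sigma+\ell(t)$ is comparable to $b+t$. Consequently $w(t)\le C(b+t)^m$, and there is a constant $C_1$ with $w(t)\ge t^m/C$ for $t\ge C_1b$.

Muckenhoupt's criterion \cite{M} states that $\int_0^Tw_1\psi^2\le4B\int_0^Tw(\psi')^2$ when $\psi(T)=0$, where $B=\sup_t\bigl(\int_0^tw_1\bigr)\bigl(\int_t^Tw^{-1}\bigr)$. We apply it on $\{w>0\}$ with $w_1=w/(b+t)^2$. For $t\ge C_1b$ the two factors are at most $Ct^{m-1}$ and $Ct^{1-m}$. For $t<C_1b$ they are at most $Cw(t)/b$ and $Cb/w(t)+Cb^{1-m}\le Cb/w(t)$. Thus $B\le C$.
\end{proof}

Write $\|v\|_{P,R}^2=\int_{B_R}Pv^2$. Let $H_P^1(B_R)$ consist of the $v\in H^1_{\rm loc}(B_R\setminus L)$ with $\|v\|_{P,R}+\|\nabla v\|_{P,R}<\infty$. Taking $w=P$ and $\sigma=0$ above, we get
\begin{equation}\label{hardyP}
\|\psi/\ell\|_{P,R}\le C\|\nabla\psi\|_{P,R}\quad\text{for }\psi\in H_P^1(B_R)\text{ vanishing near }\partial B_R .
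\end{equation}
We call $v\in H_P^1(B_R)$ \emph{$P$-harmonic} if $\dv(P\nabla v)=0$ in $B_R\setminus L$. If $L$ is a hyperplane, such a function may jump across it. We fix a smooth $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $a$ be the number attached to $P$ in the introduction. The case $L=\{0\}$ of the next lemma is in \cite{DLY2}.

\begin{lemma}\label{lemmodel}
There are $P$-harmonic functions $Y_0=1,Y_1,Y_2,\dots$, homogeneous of degrees $0=a_0\le a_1\le\dots\to\infty$ and orthogonal for every $\|\cdot\|_{P,R}$, such that each $P$-harmonic function on $B_R$ is a series $\sum c_iY_i$ converging in $\|\cdot\|_{P,R}$. Moreover $a_1=a<1$, and the elements of
\[
\cY=\operatorname{span}\{Y_i\mid i\ge1,\ a_i=a\}
\]
are bounded on $B_1$.
\end{lemma}

\begin{proof}
Let $S=S^{d-1}$. Applying \eqref{hardyP} to $f(\xi/|\xi|)$ times a radial cut-off gives $\int_SPf^2/\ell^2\le C\int_SP(f^2+|\nabla f|^2)$. With Rellich's theorem away from $L$, this shows that $H^1_P(S)$ embeds compactly in $L^2(S,P)$. So the form $\int_SP|\nabla f|^2$ has an orthogonal basis of eigenfunctions $f_0=1,f_1,\dots$, with eigenvalues $0=\lambda_0\le\lambda_1\le\dots\to\infty$. Put $Y_i=|\xi|^{a_i}f_i(\xi/|\xi|)$, where $a_i\ge0$ and $a_i(a_i+m+d-2)=\lambda_i$.

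By \eqref{hardyP}, a function $\psi\in H_P^1(B_R)$ vanishing near $\partial B_R$ is the limit of $\chi_0(\ell/\sigma)\psi$ as $\sigma\to0$. It is therefore a valid test function for a $P$-harmonic $v$. Testing with $\zeta(|\xi|)f_i$ shows that the coefficient of $f_i$ in $v$ is a combination of $r^{a_i}$ and $r^{-(a_i+m+d-2)}$. The second has infinite energy. This proves the expansion.

If $k=1$ then $S\setminus L$ has two components. So $a_1=0$, and $\cY$ is spanned by the function equal to $\pm1$ on the two sides of $L$.

If $k\ge2$ then $S\setminus L$ is connected, so $a_1>0$. Since $P$ is even, the coordinates $\xi_j$ are orthogonal to $1$. Summing the inequalities $\lambda_1\int_SP\xi_j^2\le\int_SP|\nabla\xi_j|^2$ gives $\lambda_1\le d-1$, so $a_1<1$. Let $Y$ be $P$-harmonic and homogeneous of degree $a_1$, and let $e\in L$. As $P$ is invariant along $e$, Caccioppoli's inequality for difference quotients shows that $\partial_eY$ is $P$-harmonic. It has negative degree, so it vanishes by the expansion. Thus $Y$ is a nonconstant homogeneous solution on $L^\perp\setminus\{0\}$. It is bounded on $B_1$, and $a_1\ge a$. Conversely, a first nonconstant eigenfunction on $S^{k-1}$ gives a $P$-harmonic function of degree $a>0$, so $a\ge a_1$.
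\end{proof}

By orthogonality, if the expansion of $v$ contains only degrees at least $b$, then
\begin{equation}\label{decay}
\|v\|_{P,1/2}\le(2R)^{-b-(d+m)/2}\,\|v\|_{P,R},\qquad R\ge\tfrac12 .
\end{equation}

\section{Proof of Theorem \ref{main}}\label{secproof}

We first describe the rescaled problem. Let $P\in\cP(m,K)$ and $0<\eta\le\frac12$. A \emph{thin region $\eta$-close to $P$} is a set
\[
G=\{(\xi,t)\mid \xi\in B_1,\ 0<t<\kappa w(\xi)\}
\]
together with a symmetric matrix function $A$ on $G$, where $w\ge0$ is $K$-convex along $e_1$ and
\[
\|w-P\|_{C^1(B_1)}\le\eta,\qquad0<\kappa\le\eta,\qquad|A-I|\le\eta .
\]
We use the measure $d\mu=\kappa^{-1}d\xi\,dt$, which projects to $w\,d\xi$. We write $\|\cdot\|_R$ for the $L^2(\mu)$ norm on $G\cap\{|\xi|<R\}$. A \emph{solution} is a function $U\in H^1(G)$ with $\int A\nabla U\cdot\nabla\psi\,d\mu=0$ for all $\psi\in H^1(G)$ vanishing near $|\xi|=1$.

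For any $U$ which is locally $H^1$ over $\{w>0\}$, put $\bar U(\xi)=\int_0^1U(\xi,z\kappa w(\xi))\,dz$. Then $\nabla\bar U$ differs from the vertical mean of $\nabla_\xi U$ by at most $C\eta$ times the vertical mean of $|\partial_tU|$. Together with the Poincar\'e inequality on vertical segments, this gives
\begin{equation}\label{avg1}
\|\nabla\bar U\|_R\le C\|\nabla U\|_R,\qquad\|U-\bar U\|_R\le C\eta\|\nabla U\|_R,
\end{equation}
and, for $\psi=\psi(\xi)$,
\begin{equation}\label{avg2}
\Bigl|\int_{|\xi|<R}A\nabla U\cdot\nabla\psi\,d\mu-\int_{B_R}w\nabla\bar U\cdot\nabla\psi\Bigr|\le C\eta\|\nabla U\|_R\|\nabla\psi\|_R .
\end{equation}
Set $\sigma=\eta^{1/m}$ and $\ell_\sigma=\sigma+\ell$. Apply Lemma \ref{lemhardy} to $\xi\mapsto U(\xi,z\kappa w(\xi))$, and integrate over all lines and over $z$. We obtain
\begin{equation}\label{hardyG}
\|U/\ell_\sigma\|_1\le C\|\nabla U\|_1\quad\text{if $U$ vanishes near }|\xi|=1 .
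\end{equation}
Finally let
\[
\chi=\chi_0(\ell/\sigma^{1/2}),\qquad T=\{\xi\in B_1\mid\ell(\xi)\le2\sigma^{1/2}\}.
\]
Then $\chi=1$ outside the tube $T$, and
\begin{equation}\label{chi}
|\nabla\chi|\le C/\ell_\sigma,\qquad|w-P|\le\eta^{1/2}P\ \text{ on }\operatorname{supp}\chi,\qquad w+P\le C\eta^{1/2}\ \text{ on }T .
\end{equation}

The following lemma is the main step in both the upper and the lower bound.

\begin{lemma}\label{lemkey}
There are $\theta\in(0,\frac14)$, $\eta_0>0$ and $C$, depending only on $d,m,K$, with the following property. Let $U$ be a solution on a thin region $\eta$-close to $P$, with $w>0$ and $\eta\le\eta_0$. Put $R=1-\eta^\theta\ge\frac34$. Then there is a $P$-harmonic function $v$ on $B_R$ such that for all bounded functions $Y(\xi)$ and all $R'\le R$,
\[
\bigl|\,\|U-Y\|_{R'}-\|v-Y\|_{P,R'}\bigr|\le C\eta^\theta\bigl(\|U\|_1+\sup_{B_1}|Y|\bigr).
\]
\end{lemma}

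\begin{proof}
Normalize $\|U\|_1=1$. We first show that the tube carries little energy. For Lipschitz $\zeta(\xi)$ vanishing near $\partial B_1$, testing with $\zeta^2U$ gives
\begin{equation}\label{cacc}
\|\nabla(\zeta U)\|_1\le C\|U\nabla\zeta\|_1 .
\end{equation}
Let $R_1=(1+R)/2$. By \eqref{cacc} and \eqref{hardyG},
\begin{equation}\label{crude}
\|\nabla U\|_{R_1}+\|U/\ell_\sigma\|_{R_1}\le C\eta^{-\theta}.
\end{equation}
Now let $\zeta$ be supported in $B_{R_1}$, equal to $1$ on $B_R$, with $|\nabla\zeta|\le C\eta^{-\theta}$. For $0<\gamma<1$, apply \eqref{cacc} to $\zeta\ell_\sigma^{-\gamma}$. Since $|\nabla\ell|\le C$ and $\ell_\sigma^{-\gamma}\le C/\ell_\sigma$, we get
\[
\|\nabla(\zeta\ell_\sigma^{-\gamma}U)\|_1\le C\gamma\,\|\zeta\ell_\sigma^{-\gamma-1}U\|_1+C\eta^{-2\theta},
\]
with $C$ independent of $\gamma$ and $\theta$. By \eqref{hardyG}, we can fix $\gamma$ so small that the first term on the right is absorbed by the left side. Then
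\[
\|\ell_\sigma^{-\gamma}\nabla U\|_R+\|\ell_\sigma^{-\gamma-1}U\|_R\le C\eta^{-2\theta}.
\]
Choose $\theta=\gamma/(6m)$. On $T$ we have $\ell_\sigma^\gamma\le C\eta^{3\theta}$. Taking vertical means, we conclude that
\begin{equation}\label{tube}
\int_{T\cap B_R}w\Bigl(|\nabla\bar U|^2+\frac{\bar U^2}{\ell_\sigma^2}\Bigr)\le C\eta^{2\theta}.
\end{equation}

Next we construct $v$. Let $V=\chi\bar U\in H_P^1(B_R)$. For $\psi\in C_c^\infty(B_R\setminus L)$,
\begin{equation}\label{commute}
\int P\nabla V\cdot\nabla\psi=\int P\nabla\bar U\cdot\nabla(\chi\psi)+\int P\nabla\chi\cdot(\bar U\nabla\psi-\psi\nabla\bar U).
\end{equation}
By \eqref{hardyP}, $\|\nabla(\chi\psi)\|_{P,R}\le C\|\nabla\psi\|_{P,R}$. In the first integral on the right, replace $P$ by $w$ using \eqref{chi}, and then use \eqref{avg2} and the equation for $U$. By \eqref{crude}, this integral is at most $C\eta^{1/2-\theta}\|\nabla\psi\|_{P,R}$ in absolute value. The second integral is at most $C\eta^\theta\|\nabla\psi\|_{P,R}$, by \eqref{chi}, \eqref{tube} and \eqref{hardyP}.

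Apply the Riesz representation theorem in the completion of $C_c^\infty(B_R\setminus L)$ for the norm $\|\nabla\psi\|_{P,R}$. It gives a function $V_1$ such that $v=V-V_1$ is $P$-harmonic and
\[
\|V_1\|_{P,R}\le C\|\nabla V_1\|_{P,R}\le C\eta^\theta .
\]

Finally, write
\begin{align*}
U-Y&=\chi(\bar U-Y)+(U-\bar U)+(1-\chi)(\bar U-Y),\\
v-Y&=\chi(\bar U-Y)-V_1-(1-\chi)Y .
\end{align*}
By \eqref{avg1}, \eqref{chi} and \eqref{tube}, the terms after the first are $O(\eta^\theta(1+\sup|Y|))$, in the norms $\|\cdot\|_R$ and $\|\cdot\|_{P,R}$ respectively. By \eqref{chi}, the two norms of $\chi(\bar U-Y)$ over $B_{R'}$ agree up to a factor $1+O(\eta^{1/2})$. The lemma follows.
\end{proof}

We return to $u$. Let $p$ be admissible with $m<\infty$, and work in the chart centered at a point $q\in Z$ near $p$. Given $x_0$ and $r$, the function $U(\xi,t)=u(x_0+r\xi,rt)$ is a solution on the thin region with
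\begin{equation}\label{rescale}
w(\xi)=r^{-m}\delta(x_0+r\xi),\qquad\kappa=r^{m-1}.
\end{equation}
Define
\[
E(r)=\inf_{c\in\R}\|U-c\|_1=\inf_{c\in\R}\Bigl(r^{-d-m}\int_{G(x_0,r)}(u-c)^2\,dx\,ds\Bigr)^{1/2}.
\]
We claim that if this region is $\eta$-close to $P_q$ with $\eta\le\eta_0$, then
\begin{equation}\label{step}
E(r/2)\le(2^{-a_q}+C\eta^\theta)E(r).
\end{equation}
Indeed, subtract a constant so that $\|U\|_1=E(r)$. Let $v$ be given by Lemma \ref{lemkey}, and let $c_0$ be the coefficient of $Y_0$ in its expansion. Then $\|v\|_{P,R}\le(1+C\eta^\theta)E(r)$ and $|c_0|\le CE(r)$. So
\[
2^{-(d+m)/2}E(r/2)\le\|U-c_0\|_{1/2}\le\|v-c_0\|_{P,1/2}+C\eta^\theta E(r),
\]
and \eqref{step} follows from \eqref{decay} with $b=a_q$.

Iterating \eqref{step} gives pointwise bounds.

\begin{lemma}\label{lemlocal}
Let $p$ be admissible and $\tau>0$. For $x_0$ in a neighborhood of $p$ depending on $\tau$, and $0<s<\delta(x_0)$,
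\[
|\nabla u(x_0,s)|\le C_\tau\,\delta(x_0)^{-\beta_p-\tau}\sup|\varphi| .
\]
If \eqref{loj} holds, then for $x_0$ near $p$ we have $|\nabla u(x_0,s)|\le C\delta(x_0)^{-\beta_q}\sup|\varphi|$, where $q$ is a point of $Z$ nearest to $x_0$.
\end{lemma}

\begin{proof}
Assume $\sup|\varphi|=1$ and write $\delta_0=\delta(x_0)$. We may suppose that $\delta_0$ is smaller than any given constant, since otherwise standard estimates apply. If $m=\infty$, the first bound follows from Lemma \ref{lemgrad} with $\rho=\delta_0^\tau$. The second follows with a fixed $\rho$, because then $h$ vanishes near $p$.

Let $m<\infty$. For small $\tau\ge0$ such that \eqref{der} holds, put
\[
\rho=\delta_0^{1/m+\tau},\qquad r_*=\delta_0^{1/m-m\tau}.
\]
By \eqref{der}, $|D^j\delta(x_0)|\le Cr_*^{m-j}$ for $j<m$. In the chart centered at $q$ we also have $D^m\delta(x_0)=D^mP_q+O(|x_0|+\ve)$, and $\ve\le Cr_*$. By Taylor's theorem, \eqref{Aclose} and \eqref{uniform}, the region \eqref{rescale} is $\eta(r)$-close to $P_q$ whenever
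\[
\eta(r)=C\bigl(|x_0|+r+r_*/r\bigr)
\]
is small. Since $\rho^m\le\delta_0$, Lemma \ref{lemgrad} gives, for $r\ge\rho$,
\begin{equation}\label{final}
|\nabla u(x_0,s)|\le C\rho^{-1}E(\rho)\le C\rho^{-1}(r/\rho)^{(d+m)/2}E(r).
\end{equation}

For the first bound take $q=p$ and $\tau>0$. Choose $r_0$ small and $\Lambda$ large, so that the factor in \eqref{step} is at most $2^{-(a_p-\tau)}$ when $|x_0|\le r_0$ and $\Lambda r_*\le r\le r_0$. Starting from $E(r_0)\le C$, we reach a radius $r$ comparable to $r_*$ with $E(r)\le Cr_*^{a_p-\tau}$. Then \eqref{final} gives $|\nabla u|\le C\delta_0^{-\beta_p-C'\tau}$, where $C'$ depends only on $d$ and $m$. It remains to rename $\tau$.

For the second bound take $\tau=0$, so that $r_*=\rho=\delta_0^{1/m}$, and let $q$ be nearest to $x_0$. We may assume $N\ge m$ in \eqref{loj}. Then $|x_0|\le C\delta_0^{1/N}\le Cr^{m/N}$ for $r\ge\rho$, and so $\eta(r)\le C(r^{m/N}+\rho/r)$. Hence the sum of $\eta(r)^\theta$ over the dyadic radii in $[\Lambda\rho,r_0]$ is bounded. Multiplying the inequalities \eqref{step} gives $E(r)\le C\rho^{a_q}$ at a radius $r$ comparable to $\rho$. By \eqref{final}, $|\nabla u|\le C\rho^{a_q-1}=C\delta_0^{-\beta_q}$.
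\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Cover the compact set $Z$ by finitely many of the neighborhoods in Lemma \ref{lemlocal}, and use $\delta\ge c\ve$. On the rest of $\tilde\Omega$ the gradient is at most $C\|\varphi\|_{C^2}$.
\end{proof}

\section{Optimality of the bounds}\label{secopt}

Until the proofs of the two theorems at the end of this section, we assume $(*)$ and fix one admissible point $p$ with $m<\infty$. Nothing is assumed about the other contact points. We use the chart centered at $p$, take $x_0=0$, and write $P=P_p$ and $a=a_p$.

We begin with the limit $\ve\to0$. Let $\cH$ be the space of functions $\psi$ which are $H^1$ near each point of $\overline{\Omega}_0\setminus Z$, vanish on $\partial\Omega$, and have $\nabla\psi\in L^2(\Omega_0)$. By $(*)$, the norm $\|\nabla\psi\|_{L^2(\Omega_0)}$ controls the $L^2$ norm on compact subsets of $\overline\Omega_0\setminus Z$. So $\cH$ is a Hilbert space. Let $\tilde\varphi$ be a smooth extension of $\varphi$ supported near $\partial\Omega$.

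\begin{lemma}\label{lemlimit}
As $\ve\to0$, the solution $u$ converges locally uniformly in $\Omega_0$ to the unique function $u_0\in\tilde\varphi+\cH$ with $\int_{\Omega_0}\nabla u_0\cdot\nabla\psi=0$ for all $\psi\in\cH$.
\end{lemma}

\begin{proof}
The solutions are bounded, and their energies are bounded by that of $\tilde\varphi$. By standard estimates, subsequences converge smoothly up to the boundary away from $Z$. Any limit lies in $\tilde\varphi+\cH$ and satisfies the identity for those $\psi\in\cH$ which vanish near $Z$. It remains to see that such $\psi$ are dense. By truncation it is enough to approximate bounded $\psi$. Multiply by $\chi_0(h/t)$, extended by $1$ outside the narrow region. Since $|\nabla h|^2\le Ch$, the energy of this cut-off is at most
\[
Ct^{-2}\int_{\{t<h<2t\}}h|\nabla h|^2\le C\,|\{0<h<2t\}|,
\]
which tends to zero with $t$.
\end{proof}

Since $\delta=h+O(\ve)$, the region \eqref{rescale} with $x_0=0$ is $\eta$-close to $P$ with $\eta=C(r+\ve/r^m)$, whenever this number is small. This includes $\ve=0$. On this region put
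\[
U_r(\xi,t)=r^{-a}u(r\xi,rt),\qquad\cE_\ve(r)=\inf_c\|U_r-c\|_1=r^{-a}E(r).
\]
Define $U^0_r$ and $\cE_0(r)$ in the same way from $u_0$. By Lemma \ref{lemlimit} and bounded convergence, $\cE_\ve(r)\to\cE_0(r)$ for each fixed $r$. For $Y\in\cY$ write $|Y|=\|Y\|_{P,1}$. As $\cY$ has finite dimension, this is comparable to the supremum of $Y$ on $B_1$. Let $r_j=2^{-j}$.

The next lemma says that $\cE_\ve$ is almost constant between a small fixed scale and the scale $\ve^{1/m}$.

\begin{lemma}\label{lemconserve}
There are $i_0$, $c_0>0$, $\omega\in(0,1)$ and $C$ such that the following holds if $i_0\le i\le J$ and $0<\ve\le c_0r_J^m$. For every $Y\in\cY$,
\begin{equation}\label{cons1}
\bigl|\cE_\ve(r_J)-|Y|\bigr|\le C\inf_c\|U_{r_i}-c-Y\|_1+C\bigl(r_i^\theta+(\ve/r_J^m)^\theta\bigr)|Y| .
\end{equation}
Moreover,
\begin{equation}\label{cons2}
|\cE_\ve(r_J)-\cE_\ve(r_i)|\le C\bigl(\omega^i+(\ve/r_J^m)^\theta\bigr)\sup|\varphi| .
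\end{equation}
\end{lemma}

\begin{proof}
Let $\eta_j=C(r_j+\ve/r_j^m)$. The sum $\Sigma=\sum_{j=i}^J\eta_j^\theta$ is at most $C(r_i^\theta+(\ve/r_J^m)^\theta)$. It is as small as we wish for suitable $i_0$ and $c_0$. Given $Y^j\in\cY$, write $X_j=\inf_c\|U_{r_j}-c-Y^j\|_1$.

\medskip\noindent
{\bf Claim.} \ There is a constant $\omega\in(2^{-\theta},1)$ such that for $i\le j<J$ and any $Y^j\in\cY$ we can choose $Y^{j+1}\in\cY$ with
\begin{equation}\label{rec}
|Y^{j+1}-Y^j|\le C(X_j+\eta_j^\theta|Y^j|),\qquad X_{j+1}\le\omega X_j+C\eta_j^\theta|Y^j| .
\end{equation}

\medskip
To prove the claim, subtract the optimal constant from $U_{r_j}$ and call the result $U$. Then $\|U\|_1\le X_j+C|Y^j|$. Lemma \ref{lemkey} gives a $P$-harmonic $v$ with
\[
\|v-Y^j\|_{P,R}\le\hat X:=X_j+C\eta_j^\theta(X_j+|Y^j|).
\]
Let $a'$ be the smallest degree in Lemma \ref{lemmodel} which exceeds $a$. Write $v-Y^j=c+Y'+v'$, where $Y'\in\cY$ and $v'$ contains only degrees at least $a'$. By orthogonality, $|c|+|Y'|\le C\hat X$ and $\|v'\|_{P,R}\le\hat X$. Put $Y^{j+1}=Y^j+Y'$. By homogeneity, Lemma \ref{lemkey} and \eqref{decay},
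\begin{align*}
X_{j+1}&\le2^{a+(d+m)/2}\,\|U-c-Y^{j+1}\|_{1/2}\\
&\le2^{a-a'}R^{-a'-(d+m)/2}\hat X+C\eta_j^\theta(X_j+|Y^j|).
\end{align*}
Since $2^{a-a'}<1$ and $R=1-\eta_j^\theta$, the claim follows.

Start the recursion at $j=i$ with $Y^i=Y$. Summing the second inequality in \eqref{rec}, and then the first, we get
\[
\sum_{j=i}^JX_j+\max_j|Y^j-Y|\le C\bigl(X_i+\Sigma\max_j|Y^j|\bigr).
\]
As $\Sigma$ is small, the left side is at most $C(X_i+\Sigma|Y|)$. Next, $Y^J$ is orthogonal to constants for the weight $P$, and $|w-P|\le\eta_J$ at scale $r_J$. Therefore
\[
\bigl|\cE_\ve(r_J)-|Y^J|\bigr|\le X_J+C\eta_J^{1/2}|Y^J|,
\]
and \eqref{cons1} follows.

For \eqref{cons2}, assume $\sup|\varphi|=1$ and start the recursion at $i_0$ with $Y^{i_0}=0$. Then $|Y^j|\le C$ for all $j\le J$, and \eqref{rec} gives $X_i\le C(\omega^i+(\ve/r_i^m)^\theta)$. Now apply \eqref{cons1} with $Y=Y^i$, once as stated and once with $J$ replaced by $i$.
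\end{proof}

Letting $\ve\to0$ in \eqref{cons2} shows that the limit
\[
Q_p(\varphi):=\lim_{j\to\infty}\cE_0(r_j)
\]
exists and is at most $C\sup|\varphi|$. It is a seminorm in $\varphi$, being a limit of seminorms. It takes the place of the functional $Q_\ve$ of \cite{BLY1,SW}.

\begin{lemma}\label{lemlower}
If $Q_p(\varphi)>0$, there is a constant $C$ such that for all small $\ve>0$,
\[
\sup_{G(0,C\ve^{1/m})}|\nabla u|\ge C^{-1}\ve^{-\beta_p}.
\]
\end{lemma}

\begin{proof}
Fix $i$ and $\Lambda$ large, and choose $J$ with $\Lambda\ve^{1/m}\le r_J<2\Lambda\ve^{1/m}$. By \eqref{cons2} and the convergence $\cE_\ve(r_i)\to\cE_0(r_i)$, we have $\cE_\ve(r_J)\ge Q_p(\varphi)/2$ for small $\ve$. So the oscillation of $u$ on $G(0,r_J)$ is at least $r_J^a/C$. Any two points of this set are joined within it by a path of length at most $Cr_J$. Hence $|\nabla u|\ge r_J^{a-1}/C$ at some point of it.
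\end{proof}

\begin{lemma}\label{lemrunge}
The seminorm $Q_p$ is not identically zero.
\end{lemma}

\begin{proof}
Fix $Y\in\cY$ with $|Y|=1$. In \eqref{cons1}, let $\ve\to0$ and then $J\to\infty$. This gives
\[
|Q_p(\varphi)-1|\le C\|U^0_{r_i}-Y\|_1+Cr_i^\theta,
\]
with $C$ independent of $\varphi$ and $i$. So it suffices to show that $\inf_\varphi\|U^0_r-Y\|_1\to0$ as $r\to0$. From now on $\ve=0$.

Write $x=(x_1,x'')$. Since $P(e_1)>0$, there are small $b,R_0>0$ such that $h>0$ on the double cone
\[
\mathcal C=\{0<|x_1|\le R_0,\ |x''|\le b|x_1|\}.
\]
Let $\Pi=\{|x_1|\le R_0,\ |x''|\le bR_0/2\}$. The two ends of $\Pi$, where $|x_1|\ge R_0/2$, lie in $\mathcal C$.

By homogeneity, $\|U_r^0-Y\|_{b/4}$ is a fixed multiple of $\|U^0_{br/4}-Y\|_1$. So we may work at scale $r$ with the norm $\|\cdot\|_{b/4}$. The functions $U_r^0$ form a linear space as $\varphi$ varies. By duality, we must prove the following. Let $f$ be supported in $\{|\xi|\le b/4\}$, with $\|f\|_1=1$ and $\int fU_r^0\,d\mu=0$ for every $\varphi$. Then
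\begin{equation}\label{goal}
\int fY\,d\mu\to0\quad\text{as }r\to0,\text{ uniformly in }f.
\end{equation}

The functional $\psi\mapsto\int f\psi\,d\mu$ is bounded on $\cH$. To see this, multiply $\psi$ by a cut-off function of $x_1$ whose derivative is supported in the ends of $\Pi$. Then apply Lemma \ref{lemhardy} with $w=h$ and $\sigma=1$ on the slices $s=zh(x)$, $0<z<1$. This bounds the $L^2$ norm of $\psi$ over $\Pi$ by its energy and its $L^2$ norm over the ends, which stay away from $Z$. Hence there is a $W\in\cH$ with
\begin{equation}\label{dual}
r^{2-d-m}\int_{\Omega_0}\nabla W\cdot\nabla\psi=\int f\psi\,d\mu\qquad\text{for all }\psi\in\cH .
\end{equation}
The function $W$ is harmonic in $\Omega'=\Omega_0\setminus\overline{G(0,br/4)}$. Take $\psi=u_0-\tilde\varphi$. By Lemma \ref{lemlimit} and the assumption on $f$, we get $\int_{\partial\Omega}\varphi\,\partial_\nu W=0$ for every $\varphi$. So $W$ has zero Cauchy data on $\partial\Omega$. By unique continuation, it vanishes at every point that can be joined to $\partial\Omega$ within $\Omega'$.

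We show that for small $r$ this includes all points over $\{r/2<|x|<r,\ h(x)>0\}$. By $(*)$, fix two paths in $\Omega_0$ joining points over the two ends of $\Pi$ to $\partial\Omega$. For small $r$ they lie in $\Omega'$. If $|x''|\le br/4$, then $x\in\mathcal C$, and we reach an end of $\Pi$ by moving parallel to $e_1$ away from the origin. If $|x''|>br/4$, the line through $x$ parallel to $e_1$ misses $\overline B_{br/4}$. By $K$-convexity, $h\ge h(x)/K$ on this line on at least one side of $x$, so again we reach an end.

In the rescaled variables, therefore, $W$ vanishes for $\frac12<|\xi|<1$. Then \eqref{dual} gives $\int_GA\nabla W\cdot\nabla\psi\,d\mu=\int f\psi\,d\mu$ for $\psi=W$, and also for every Lipschitz function $\psi(\xi)$. The first choice and \eqref{hardyG} give
\[
\|\nabla W\|_1+\|W/\ell_\sigma\|_1\le C .
\]
Now take $\psi=\chi Y$, where $\eta=Cr$. By \eqref{hardyP}, the function $P(|\nabla Y|^2+Y^2/\ell^2)$ is integrable on $B_1$. So $\|\nabla(\chi Y)\|_1\le C$, and \eqref{avg2} and \eqref{chi} yield
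\begin{align*}
\int fY\,d\mu&=\int P\nabla\bar W\cdot\nabla(\chi Y)+O(\eta^{1/4})\\
&=\int P\nabla(\chi\bar W)\cdot\nabla Y+\int P\nabla\chi\cdot(Y\nabla\bar W-\bar W\nabla Y)+O(\eta^{1/4}).
\end{align*}
The first integral in the last line vanishes, because $Y$ is $P$-harmonic. The second is at most
\[
C\Bigl(\int_TP\bigl(|\nabla Y|^2+Y^2/\ell^2\bigr)\Bigr)^{1/2}
\]
in absolute value. This tends to zero as the tube $T$ shrinks to $L$, which proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
Let $p\in Z$ and $\tau>0$, and let $q\in Z$ lie in the neighborhood of $p$ given by Lemma \ref{lemlocal}. If $m_q<\infty$, then Lemmas \ref{lemlower} and \ref{lemrunge} at $q$, compared with the upper bound near $p$, show that $\beta_q\le\beta_p+\tau$. If $m_q=\infty$ this is trivial. So $p\mapsto\beta_p$ is upper semicontinuous, and it attains its maximum at some $p\in Z$.

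If $m_p<\infty$, take $\mathcal N=\{Q_p=0\}$ and apply Lemmas \ref{lemlower} and \ref{lemrunge}. If $m_p=\infty$ then $\beta=0$. In that case take for $\mathcal N$ the locally constant functions, and use the tangential derivative of $\varphi$ on $\partial\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rankone}]
Let $p\in Z$. If $D^2h(p)\ne0$, then $p$ is admissible with $m=2$, and $k$ is the rank of $D^2h(p)$. Lemmas \ref{lemgrad} and \ref{lemder} give $|\nabla u|\le C\ve^{-1/2}$ near $p$. If $k\ge2$ then $\beta_p<\frac12$, and Lemma \ref{lemlocal} gives $|\nabla u|=o(\ve^{-1/2})$ near $p$.

Suppose $D^2h(p)=0$, and let $\tau>0$. On a ball about $p$ we have $|D^2\delta|\le\tau^2$ for small $\ve$. Let $x_0$ lie in the concentric ball of half the radius, with $\delta_0=\delta(x_0)$ small, and put $\rho=\delta_0^{1/2}/\tau$. Since $\delta\ge0$, Taylor's theorem gives $|\nabla\delta(x_0)|\le2\delta_0/\rho$. Hence $|\nabla\delta|\le3\delta_0/\rho$ on $B_\rho(x_0)$. Lemma \ref{lemgrad} shows that $|\nabla u|\le C\tau\ve^{-1/2}+C_\tau$ near $p$, with $C$ independent of $\tau$.

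Since $Z$ is compact, the general bound and (i) follow. For (ii), a point of rank one has $\beta_p=\frac12$, and we apply Lemmas \ref{lemlower} and \ref{lemrunge}.
\end{proof}

\section{Examples}\label{secex}

In these examples $(*)$ holds. We write $\sup|\nabla u|\asymp\ve^{-\beta}$ if the two sides are comparable for generic $\varphi$.

\subsection{Quadratic and quartic directions}

In $\R^3$, let $D_1$ and $D_2$ be the regions
\[
x^2+y^4+\bigl(z\pm(1+\ve/2)\bigr)^2<1 .
\]
They are strictly convex and real-analytic, and the gap is comparable to $\ve+x^2+y^4$. Here $P=x^2$ and $k=1$, so
\[
\sup_{\tilde\Omega}|\nabla u|\asymp\ve^{-1/2}.
\]
Thus the improvement over $\ve^{-1/2}$ found in \cite{LY1,DLY2} does not extend to all strictly convex bodies. For perfect conductors with such a gap the rate is $\ve^{-3/4}$ \cite{SW}.

\subsection{Arbitrary vanishing orders}

Suppose that the gap is comparable to \eqref{SWgap} in a single box, with some $\alpha_j$ finite. Then $m=2\min_j\alpha_j$, and $k$ is the number of indices at which the minimum is attained. If $k=1$ then $\sup|\nabla u|\asymp\ve^{-1/m}$, whatever the dimension and the other $\alpha_j$.

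If $k\ge2$, the rate depends on the polynomials $P_p$. Suppose that each of them is a multiple of $|y|^m$, where $y$ is the projection to $L^\perp$. Then $\lambda=k-1$ and $\sup|\nabla u|\asymp\ve^{-\beta}$, where
\[
\beta=\frac{m+k-\sqrt{(m+k-2)^2+4(k-1)}}{2m}.
\]
For $m=2$ and $k=n-1$ this is the rate for balls in \cite{DLY1}.

\subsection{Contact along a curve}

Two examples in \cite{SW} are a torus fitting tightly around another torus, and a ball filling the hole of a torus. In both, $Z$ is a circle and $D^2h$ has rank one along it. So $\sup|\nabla u|\asymp\ve^{-1/2}$.

The same rate holds for a smooth convex body with a piece of round cylinder in its boundary, lying on a flat face of another convex body. Here $Z$ is a segment and \eqref{loj} fails at its endpoints, but Theorem \ref{rankone} applies.

\subsection{A contact point which is not admissible}\label{secinad}

In $\R^3$, let $D_1$ have a flat top near the origin, and let the bottom of $D_2^\ve$ be the graph of $\ve+h$ there. Let $M(\ve)$ be the supremum of $\sup|\nabla u|$ over $\|\varphi\|_{C^2}\le1$. Start with
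\[
h_1(x)=e^{-1/|x|^2}\bigl(x_2^2+\sin^4(1/|x|)\bigr).
\]
Its zeros are the origin and a sequence of isolated points $q_j\to0$, at which the Hessian has rank one. Choose bump functions $\psi_j\ge0$ with disjoint supports and $\psi_j(q_j)=1$. Put $h_{j+1}=h_j+t_j\psi_j$, where the numbers $t_j>0$ are chosen inductively as follows.

By Theorem \ref{rankone} for the gap $h_j$, there is an $\ve_j<1/j$ with $M(\ve_j)>\ve_j^{-1/2+1/j}$. For this fixed $\ve_j$ the inequality survives small smooth perturbations of the domain. We take $t_j,t_{j+1},\dots$ so small that it survives all later steps, and that $h=\lim h_j$ is smooth and vanishes to infinite order at $0$.

For the gap $h$ we have $Z=\{0\}$ and $m=\infty$, so \eqref{beta} would give $\beta=0$. However,
\[
\limsup_{\ve\to0}\frac{\log M(\ve)}{\log(1/\ve)}=\frac12 .
\]
The gap $e^{-1/|x|^2}$ has the same contact set and the same Taylor series, and it is convex near $0$, so its exponent is $0$. Hence admissibility cannot be dropped from Theorem \ref{main}.

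\end{document}
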